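# VC density equals dp-rank in dp-minimal, stable and distal theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a dp-minimal theory a formula in $m$ variables has at most $n^{m+o(1)}$ types over any $n$ parameters. We also prove that the VC density function of a stable or distal theory is $m$ times its dp-rank.

## 1. Introduction

Let $T$ be a complete one-sorted $L$-theory with infinite models. For a formula $\varphi(x;y)$, let $\pi_\varphi(n)$ be the largest number of $\varphi$-types in $x$ over at most $n$ parameters. Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko [1, 2] studied the *VC density function*
$$\operatorname{vc}^T(m)=\sup_{|x|=m}\ \inf\{\alpha:\pi_\varphi(n)=O(n^\alpha)\}.$$

An *ICT pattern of depth $N$* consists of formulas $\theta_j(x;e_{j,i})$, for $j\le N$ and $i\in\omega$, such that for each $f:[N]\to\omega$ some $x$ satisfies exactly those with $i=f(j)$. The *dp-rank* of a sort is the supremum of these depths, in $\mathbb N\cup\{\infty\}$. Write $\operatorname{dp}(T)$ for the dp-rank of the home sort. The theory is *dp-minimal* if $\operatorname{dp}(T)=1$.

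ICT patterns give $\operatorname{vc}^T(m)\ge m\operatorname{dp}(T)$. The basic questions concern the converse.

1. Does dp-minimality imply $\operatorname{vc}^T(m)=m$ [10, Question 1.2]? Even $\operatorname{vc}^T(1)<2$ is left open in [2, §2.5]; see also [8].
2. Does $\operatorname{vc}^T(1)<\infty$ imply $\operatorname{vc}^T(m)<\infty$? Is $\operatorname{vc}^T(m)=m\operatorname{vc}^T(1)$? See [1, §3.2] and [2, §4.6].

**Previous results.**

- The equality $\operatorname{vc}^T(m)=m$ holds for weakly o-minimal theories [1] and for algebraically closed valued fields (Basu–Patel [4]). For VC-minimal theories it holds when $m\le2$ (Guingona [10]).
- For $\mathbb Q_p$ the bound in [1] is $2m-1$.
- For theories of finite U-rank without the finite cover property, the bound in [2] is $m\operatorname U(T)$.
- Density equals dp-rank if the parameters are required to form an indiscernible sequence (Guingona–Hill [11]).
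- Monadically dependent graph classes have neighborhood complexity $n^{1+o(1)}$ (Dreier, Mählmann, McCarty, Pilipczuk and Toruńczyk [9]).

The preprint [15] asserts that density exceeds dp-rank by at most one. Its proof of Theorem 4.2 treats a family of the right cardinality as a maximum class without bounding its VC dimension. We do not use that assertion.

**New results.**

**Theorem A.** *If $T$ is dp-minimal, then $\operatorname{vc}^T(m)=m$ for every $m$.*

**Theorem B.** *If $T$ is stable or distal, then $\operatorname{vc}^T(m)=m\operatorname{dp}(T)$ for every $m\ge1$.*

Theorem A answers the first question. It gives the optimal exponent for $\mathbb Q_p$, for all P-minimal and VC-minimal theories, and for all dp-minimal fields. It also shows that in any theory, $\operatorname{vc}^T(1)<2$ implies $\operatorname{vc}^T(m)=m$.

Theorem B answers the second question for stable and for distal theories. It replaces the U-rank exponent of [2] by the exact value, with no assumption of superstability or about the finite cover property. We do not prove the equality for all theories of finite dp-rank.

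The proof of Theorem A does not use completeness of $T$, provided $\pi_\varphi$ is maximized over all models. Monadically dependent theories are dp-minimal [5], so we obtain the following extension of the bound in [9].

**Corollary C.** *On a monadically dependent class of structures, each formula $\varphi(x;y)$ has at most $n^{|x|+o(1)}$ types over $n$ parameters.*

The $o(1)$ cannot be removed, even for nowhere dense graphs [9].

**Outline.** Too many types produce a system of definable sets that have a common point, although their parameters share no common information (§3). A chaining argument reduces Theorem A to one variable (§4). We then make as many of the parameters independent as possible (§5). The resulting extremal system cannot exist in the distal, dp-minimal or stable case (§§6–9).

## 2. Coarse dimension

We may assume $\operatorname{dp}(T)<\infty$. Then every sort has finite dp-rank and $T$ is NIP. We use the following facts; see [19] for background.

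- **(F1)** The dp-rank of $M^k$ is $k\operatorname{dp}(T)$ [16]. If $v$ lies in a sort of dp-rank less than $N$, then among $N$ sequences mutually indiscernible over $A$, one is indiscernible over $Av$.
- **(F2)** Each $\pi_\psi$ is polynomially bounded (Sauer–Shelah). A formula with parameters holds on a finite or cofinite part of any indiscernible set.
- **(F3)** (Chazelle–Welzl [6].) For each $\psi(x;y)$ there is $c\in(0,1)$ with this property. Every finite set $D$ of parameters can be split into pairs, with at most one element left over, so that each $x$ separates $O(|D|^{1-c})$ pairs. Here $x$ *separates* $b,b'$ if $\psi(x;b)\not\leftrightarrow\psi(x;b')$.

### The ambient structure

Fix $m$, put $\ell=m\operatorname{dp}(T)$, and **suppose for a contradiction that $\operatorname{vc}^T(m)>\ell$**. Then there are $\varphi(x;y)$ with $|x|=m$, a real $\epsilon_0>0$, models $M_k$, and finite parameter sets $B_k$ with $|B_k|\to\infty$, over which there are at least $|B_k|^{\ell+\epsilon_0}$ $\varphi$-types. Passing to a reduct, we assume $L$ is countable. This preserves stability and does not increase dp-rank; for distality see §6.

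Let $V_k$ consist of the elements of $M_k$, regarded as atoms, and the hereditarily finite sets over them. Equip it with the $L$-structure on the atoms, membership, cardinality, a well-order $\prec$, and a constant $B$ for $B_k$. Let $\mathbb U$ be a monster model of the theory of a nonprincipal ultraproduct of the $V_k$.

The atoms of $\mathbb U$ form a model $M\models T$. Its other elements are called *pseudofinite sets*. Put $n=|B|$. Statements about finite sets with uniform constants transfer to $\mathbb U$. We make choices definably by taking the $\prec$-least candidate, and exponents of $n$ in our constructions are rational.

"Formula" means $L$-formula. Unless otherwise stated, $\operatorname{dcl}$, $\equiv$ and indiscernibility refer to $\mathbb U$.

For a pseudofinite set $D$, a finite tuple $a$ and a small set $C$, define
$$\delta(D)=\operatorname{st}\frac{\log|D|}{\log n},\qquad \delta(a/C)=\inf\{\delta(D):a\in D\in\operatorname{dcl}(C)\}.$$
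We write $\delta(a)$ for $\delta(a/\emptyset)$ when $a$ is a tuple from $M$. This is Hrushovski's coarse dimension [13]. Since cardinality is definable, it has the standard properties:

- **(D1)** $\delta(ab/C)=\delta(a/Cb)+\delta(b/C)$. Also, $\delta(a/C)$ is the infimum of $\delta(a/C_0)$ over finite $C_0\subseteq C$.
- **(D2)** For each small $Z$ there is $a'\equiv_Ca$ with $\delta(a'/CZ)=\delta(a/C)$. Each nonempty pseudofinite $D\in\operatorname{dcl}(C)$ has an element $a$ with $\delta(a/C)=\delta(D)$.
- **(D3)** The condition $\delta(a/Cb)\ge\alpha$ on $(a,b)$ is type-definable over $C$.

When $\delta(a/C)<\infty$, put
$$I(a;z\mid C)=\delta(a/C)-\delta(a/Cz).$$
By (D1), this satisfies the chain rules of mutual information, is at most $\delta(z/C)$, and is symmetric when both dimensions are finite. Write $a\perp_Cz$ if it vanishes. Until §7, "independent" refers to $\perp$.

A *copy* of $a$ over $C$ is a realization of $\operatorname{tp}(a/C)$. By (D2), we may choose it independent over $C$ from everything chosen so far. We then call it an *independent copy*.

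- **(D4)** If $uv\perp e$ and $v'$ is an independent copy of $v$ over $ue$, then $v'\perp_uv$ and $uvv'\perp e$.

Indeed, $\delta(v'/uve)=\delta(v/ue)=\delta(v/u)=\delta(v'/u)$.

### Three tools

Call $\theta(M;w)$ *thin over $C$* if there is $\gamma>0$ such that $I(w;x\mid C)\ge\gamma$ for every $x\in\theta(M;w)$. The set remains thin over $CZ$ if $w\perp_CZ$.

**Lemma 2.1.** *Let $e_1,\dots,e_N$ be independent over $C$, and suppose $\theta_j(v;e_j)$ holds for all $j$. The formulas may have parameters from $C$. Suppose $\theta_j(v';e')$ fails whenever $v'\equiv_Cv$, $e'\equiv_Ce_j$ and $e'\perp_Cv'$. Then the sort of $v$ has dp-rank at least $N$. In particular, this holds if all the sets $\theta_j(M;e_j)$ are thin over $C$.*

*Proof.* Fix $t\in\mathbb N$. For $j=1,\dots,N$ in turn, replace $e_j$ by $t$ independent copies over $C$ and all the other tuples currently present. We obtain a $C$-independent array $(e_{j,i})$ in which every transversal is a copy of $\bar e$ over $C$.

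For a given transversal choose a corresponding copy $v'$ of $v$, with the array independent from $v'$ over $C$ and the transversal. Each entry outside the transversal is then independent from $v'$ over $C$, so its formula fails at $v'$. Compactness gives an ICT pattern of depth $N$. ∎

**Lemma 2.2.** *Let $\psi(x;y)$ be a formula, $\delta(b/C)<\infty$ and $\sigma>0$. There is $b^*\in\operatorname{dcl}(Cb)$ with $b^*\preceq b$ and $\delta(b^*/C)\le\sigma$, such that $\psi(M;b)\triangle\psi(M;b^*)$ is thin over $C$. If $b\in B$, we may take $b^*\in B$.*

*Proof.* Take $c$ from (F3). Choose a set of parameters $D\in\operatorname{dcl}(C)$ containing $b$ with $\delta(D)<\delta(b/C)+c\sigma/2$. If $b\in B$, choose $D\subseteq B$.

Pair up $D$ by (F3), and let the smaller member of each pair represent both. Repeat on the representatives, including any leftover element, until at most $n^\sigma$ remain. Let $b^*$ be the final representative of $b$.

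After $j$ rounds there are $d_j=\lceil|D|/2^j\rceil$ representatives, each representing at most $2^j$ elements. So the number of elements that a given $x$ separates from their final representatives is at most
$$\sum_{j:\,d_j>n^\sigma}2^j\,O(d_j^{1-c})=O(|D|n^{-c\sigma}).$$
If $x$ separates $b$ from $b^*$, it follows that $\delta(b/Cx)<\delta(b/C)-c\sigma/2$. ∎

For $\bar a=(a_1,\dots,a_r)$, write $a_{\ne i}$ for the tuple with $a_i$ omitted, and put
$$\Delta_{\bar a}(z\mid C)=\sum_i I(a_i;z\mid Ca_{\ne i}).$$
Then $\Delta_{\bar a}(zz'\mid C)=\Delta_{\bar a}(z\mid C)+\Delta_{\bar a}(z'\mid Cz)$ and $\Delta_{\bar a}(z\mid C)\le rI(\bar a;z\mid C)$.

Call $\bar a$ *expanding over $C$* if there is $K\ge1$ such that
$$I(\bar a;z\mid C)\le K\Delta_{\bar a}(z\mid C)\quad\text{for all }z.\tag{1}$$
This is a coarse form of approximate tensorization of entropy.

**Lemma 2.3.** *Let $C$ be countable, $\delta(\bar a/C)<\infty$ and $\epsilon>0$. There is a countable $C'\supseteq C$ such that $\Delta_{\bar a}(C'\mid C)<\epsilon$ and $\bar a$ is expanding over $C'$.*

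*Proof.* Take $K>\max(1,\delta(\bar a/C)/\epsilon)$ and set $G(C')=I(\bar a;C'\mid C)-K\Delta_{\bar a}(C'\mid C)$. If (1) fails over $C'$, it fails for a finite $z$, and then $G(C'z)>G(C')$.

Starting from $C$, keep adjoining such tuples, and take unions at limit stages. The function $G$ is continuous at these stages. There is no strictly increasing $\omega_1$-sequence of reals, so the process stops at a countable $C'$. Finally, $G(C')\ge0$ gives $\Delta_{\bar a}(C'\mid C)<\epsilon$. ∎

## 3. Systems

An *$(r,s)$-system* over a countable set $C$, with $r\ge1$, consists of subsets
$$X_i=\chi_i(M;a_i)\quad(i\le r),\qquad E_j=\theta_j(M;e_j)\quad(j\le s)$$
of $M^m$, with parameters of finite dimension over $C$, such that:

- **(S1)** all $r+s$ sets have a common point;
- **(S2)** the $s+1$ tuples $\bar a,e_1,\dots,e_s$ are independent over $C$, and each $E_j$ is thin over $C$;
- **(S3)** for some $\epsilon>0$, every $x\in X_1\cup\dots\cup X_r$ satisfies $\Delta_{\bar a}(x\mid C)\ge\epsilon$.

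**Lemma 3.1.**

*(a) If $Z$ is countable, $\Delta_{\bar a}(Z\mid C)<\epsilon$ and $\bar e\perp_{C\bar a}Z$, the same sets form a system over $CZ$.*

*(b) If $r\ge2$, deleting one $X_i$ leaves a system with the same $\epsilon$. In particular, every $X_i$ is thin with constant $\epsilon$.*

*Proof.* Part (a) follows from $\Delta_{\bar a}(x\mid CZ)\ge\Delta_{\bar a}(x\mid C)-\Delta_{\bar a}(Z\mid C)$.

For (b), suppress $C$, put $y=a_{\ne i}$, and let $x\in X_j$ with $j\ne i$. Replacing $x$ by a copy over $y$, assume $a_i\perp_yx$. The $i$th term of $\Delta_{\bar a}(x)$ then vanishes. For $h\ne i$,
$$I(a_h;x\mid a_{\ne h})=I(\bar a;x)-I(a_{\ne h};x)\le I(y;x)-I(y_{\ne h};x)=I(a_h;x\mid y_{\ne h}).$$
Hence $\Delta_y(x)\ge\Delta_{\bar a}(x)\ge\epsilon$. ∎

**Proposition 3.2.** *There is an $(\ell+1,0)$-system.*

*Proof.* We use a form of order shattering [3]. Let $A$ be a finite ordered set and $\mathcal F\subseteq\{0,1\}^A$. Call $S\subseteq A$ *controllable* if, for all functions $g_b:\{0,1\}^{A_{<b}}\to\{0,1\}$ $(b\in S)$, some $f\in\mathcal F$ satisfies
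$$f(b)=g_b(f|_{A_{<b}})\quad\text{for all }b\in S.$$
Controllable sets are shattered, and their subsets are controllable.

There are at least $|\mathcal F|$ controllable sets. This is clear for $A=\emptyset$. Otherwise split $\mathcal F$ according to the value at $b=\min A$, obtaining families $\mathcal F_0,\mathcal F_1$ on $A\setminus\{b\}$. A set controllable for either is controllable for $\mathcal F$. If $S$ is controllable for both, then $S\cup\{b\}$ is controllable for $\mathcal F$. The bound follows by induction.

Apply this in $\mathbb U$ to the $\varphi$-types over $(B,\prec)$. By (D2), there is a controllable $S$ with $\delta(S/\emptyset)>\ell$. By NIP it has standard finite size. Take a minimal $S_0\subseteq S$ with $\delta(S/S_0)=0$. Elements of $B$ have dimension at most $1$, so $S_0$ contains distinct elements $y_1,\dots,y_{\ell+1}$. Minimality gives $\delta(y_i/y_{\ne i})>0$.

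By Lemma 2.3, choose $C$ over which $\bar y$ is expanding and every $\delta(y_i/C)$ is positive. Apply Lemma 2.2 to $\varphi$ and $y_i$ with $\sigma<\delta(y_i/C)$. It gives $y_i^*\in B$, necessarily with $y_i^*\prec y_i$, such that
$$X_i=\varphi(M;y_i)\triangle\varphi(M;y_i^*)$$
is thin. Put $a_i=(y_i,y_i^*)$, which is interdefinable with $y_i$ over $C$. Controllability, applied to $g_{y_i}(f)=1-f(y_i^*)$, gives (S1). Thinness and (1) give (S3). ∎

## 4. From one variable to many

In this section assume $\operatorname{vc}^T(1)=1$.

**Lemma 4.1.** *Suppose the subsets $\theta_j(M;b_j)$ of $M$, for $j\le r$, have a common point, and each $\delta(b_j/C)$ is finite. For every $\eta>0$, one of these sets contains a point $u$ such that $\delta(u/Cb_j)\le2\eta$ for all $j$.*

*Proof.* Choose $D_j\in\operatorname{dcl}(C)$ containing $b_j$ with $\delta(D_j)\le\delta(b_j/C)+\eta$. Define a pseudometric on $M$ by
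$$\rho(u,v)=\max_j\frac{|\{b\in D_j:\theta_j(u;b)\not\leftrightarrow\theta_j(v;b)\}|}{|D_j|}.$$
For $k\in\mathbb N$, let $N_k\in\operatorname{dcl}(C)$ be a maximal set with pairwise distances greater than $n^{-k\eta}$. By (F2), $\log|N_k|=O(\log n)$.

Dudley's sampling argument gives $\delta(N_k)\le k\eta$, as follows. Sample $t=\lceil2n^{k\eta}\log|N_k|\rceil+1$ parameters from each $D_j$. With positive probability they distinguish all points of $N_k$. Coding the $\theta_j$ by one formula and using $\operatorname{vc}^T(1)=1$, we get $|N_k|=O(t^{1+\alpha})$ for every standard $\alpha>0$.

For large $k$, some $u_k\in N_k$ is at distance zero from the common point. Going downwards, let $u_{h-1}$ be the least point of $N_{h-1}$ within distance $n^{-(h-1)\eta}$ of $u_h$. Thus $u_{h-1}\in\operatorname{dcl}(Cu_h)$.

Let $k_j$ be least with $\theta_j(u_{k_j};b_j)$. If $k_j>0$, then $b_j$ distinguishes $u_{k_j}$ from $u_{k_j-1}$, so
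$$\delta(b_j/Cu_{k_j})\le\delta(D_j)-(k_j-1)\eta.$$
Hence $I(b_j;u_{k_j}\mid C)\ge(k_j-2)\eta$. Since $\delta(u_{k_j}/C)\le k_j\eta$, symmetry gives $\delta(u_{k_j}/Cb_j)\le2\eta$. This also holds if $k_j=0$.

Take $u=u_h$ with $h=\min_jk_j$. It lies in one of the sets, and it belongs to $\operatorname{dcl}(Cu_{k_j})$ for every $j$. ∎

**Proposition 4.2.** *If $\operatorname{vc}^T(1)=1$, then $\operatorname{vc}^T(m)=m$ for all $m$.*

*Proof.* We prove the following by induction on $k$.

> Let $X_0,\dots,X_k\subseteq M^k$ have a common point, where $X_i$ is $L$-definable over $Ca_i$ and $\delta(a_i/C)<\infty$. For each $\eta>0$, some $X_i$ contains a point $x$ with $\delta(x/Ca_{\ne h})\le\eta$ for all $h$.

The case $k=0$ is trivial. For $k>0$, apply Lemma 4.1 to the first-coordinate projections of the sets $\bigcap_{i\ne j}X_i$. We obtain $j$ and a point $u$ in the $j$th projection with $\delta(u/Ca_{\ne h})\le\eta/2$ for all $h$.

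The $k$ fibers over $u$ of the sets $X_i$, $i\ne j$, have a common point in $M^{k-1}$. By induction over $Cu$, one of them contains a point $v$ with
$$\delta\big(v/Cu(a_i)_{i\ne j,h}\big)\le\eta/2\quad\text{for all }h\ne j.$$
Therefore $\delta(v/Cua_{\ne h})\le\eta/2$ for every $h$, including $h=j$. The point $x=(u,v)$ proves the claim.

If $\operatorname{vc}^T(m)>m$, apply the claim to the $(m+1,0)$-system of Proposition 3.2. It gives $x\in\bigcup X_i$ with $\Delta_{\bar a}(x\mid C)\le(m+1)\eta$. For small $\eta$ this contradicts (S3). ∎

## 5. An extremal system

This section applies to every theory of finite dp-rank.

Among all systems with $r+s=\ell+1$, choose one with $r$ least. Then $r\ge2$. Otherwise its sets would be thin with independent parameters, and Lemma 2.1 would give $M^m$ dp-rank greater than $\ell$.

Apply Lemma 2.3, choosing the new base independent from $\bar e$ over $C\bar a$. By Lemma 3.1(a), we may thus assume that $\bar a$ is expanding. Name the base by constants, and fix a common point $x\in\operatorname{dcl}(\bar a\bar e)$. We may later name any countable $Z$ with $\bar a\bar e\perp Z$, since this preserves both the system and (1).

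Put
$$Y_i=\bigcap_{h\ne i}X_h\cap\bigcap_jE_j.$$
This set is $L$-definable over $a_{\ne i}\bar e$. Choose an integer $N$ greater than the dp-rank of the sort of $\bar a$, and fix $0<\eta<\epsilon/(3rN)$.

The next lemma is the main step. A parameter carrying little information about $a_{\ne i}$ can cut $Y_i$ in only $n^{o(1)}$ ways. Its proof uses a form of dependent random choice.

**Lemma 5.1.** *Let $y=a_{\ne i}$ and $Y=Y_i$. Suppose $\delta(b)<\infty$, $yb\perp\bar e$ and $I(y;b)<\eta$. Given a formula $\psi$, let $b_0$ be the least parameter with*
$$\psi(M;b_0)\cap Y=\psi(M;b)\cap Y.$$
*Then $\delta(b_0/y\bar e)=0$.*

*Proof.* Suppose not, and choose $0<\sigma<\min(\eta,\delta(b_0/y\bar e))$. We construct an $(r-1,s+1)$-system.

*Step 1: a thin set meeting $Y$.* Apply Lemma 2.2 over $y$ to obtain $b^*$. Let $b'$ be an independent copy of $b$ over $yb^*\bar e$. Put
$$w=(b,b'),\qquad W_w=\psi(M;b)\triangle\psi(M;b').$$
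By (D4), $yw\perp\bar e$. Every point of $W_w$ separates $b^*$ from $b$ or from $b'$, so $W_w$ is thin over $y$.

Let $b_0'$ correspond to $b'$ as $b_0$ does to $b$. Then
$$\delta(b_0'/yb\bar e)=\delta(b_0/yb^*\bar e)\ge\delta(b_0/y\bar e)-\sigma>0.$$
Since $b_0\in\operatorname{dcl}(yb\bar e)$, we have $b_0'\ne b_0$. Thus $W_w$ meets $Y$.

Also $\delta(w)\le2\delta(b)$ and $\delta(w/y)\ge2\delta(b/y)-\sigma$. Hence $I(y;w)<3\eta$.

*Step 2: making its parameter independent.* Take independent copies $w_1,\dots,w_N$ of $w$ over $y\bar e$. Then take an independent copy $y'$ of $y$ over $\bar w\bar e$. By (D4), $yy'\bar w\perp\bar e$ and
$$I(y';y)\le I(y';\bar w)=I(y;\bar w)\le NI(y;w)<3N\eta.$$

Let $\theta(y';w)$ be the formula, with parameters $\bar e$, saying that $W_w$ meets the set defined like $Y$ from $y'\bar e$. Then $\theta(y';w_j)$ holds for every $j$. The sort of $y'$ has dp-rank less than $N$. So Lemma 2.1 over $y\bar e$ gives $y'',w'$ with
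$$y''\equiv_{y\bar e}y',\qquad w'\equiv_{y\bar e}w,\qquad w'\perp_{y\bar e}y'',\qquad\theta(y'';w').$$

Since $y''\bar e\equiv y\bar e$, Lemma 3.1(b) shows that $y''\bar e$ defines an $(r-1,s)$-system. We have $\Delta_{y''}(y)<3rN\eta<\epsilon$ and $yy''\perp\bar e$. By Lemma 3.1(a), it is also a system over $y$.

The set $W_{w'}$ is thin over $y$ and meets the intersection of this system. Moreover $w'\perp_yy''\bar e$. Adding it as $E_{s+1}$ contradicts the minimality of $r$. ∎

Call two copies of $x$ *adjacent* if, as a pair, they are a copy of $(x_0,x_1)$ for some infinite sequence $x=x_0,x_1,\dots$ indiscernible over some $a_{\ne i}\bar e$.

**Lemma 5.2.** *Suppose $\delta(b)<\infty$ and $\bar ab\perp\bar e$.*

*(a) For each $\tau>0$ there is a copy $(\bar a',x')$ of $(\bar a,x)$ over $\bar e$ such that $\bar a'b\perp\bar e$, $I(\bar a';b)<\tau$, and a finite chain of adjacent copies leads from $x$ to $x'$.*

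*(b) If $I(\bar a;b)<\eta$ and $\psi(x;b)$ holds, then some copy $x'$ of $x$ satisfies $\psi(x';b)$ and $x'\perp b$.*

*Proof.* Put $\lambda=1-1/(rK)$. By (1), some $y=a_{\ne i}$ satisfies $I(y;b)\le\lambda I(\bar a;b)$. Suppose $\bar a'\equiv_{y\bar e}\bar a$ and $\bar a'\perp_{y\bar e}b$. Then $\delta(\bar a'/y\bar eb)=\delta(\bar a/y)$, and so
$$\bar a'b\perp\bar e,\qquad I(\bar a';b)=I(y;b)\le\lambda I(\bar a;b).\tag{2}$$

For (a), take an infinite independent sequence of copies of $\bar a$ over $y\bar e$. By Ramsey's theorem, compactness and (D3), we may assume that it is indiscernible over $y\bar e$ and begins with $\bar a$. Move it over $\bar a\bar e$ so that its second term $\bar a'$ is independent from $b$ over $\bar a\bar e$. Then (2) holds, and $x$ is adjacent to the corresponding point $x'$. Iterate.

For (b), take $b_0$ from Lemma 5.1, and let $\bar a'$ be an independent copy of $\bar a$ over $y\bar eb_0$. As $\delta(b_0/y\bar e)=0$, we have $\bar a'\perp_{y\bar e}b$, so (2) holds. The corresponding point $x'$ lies in $Y_i\cap\psi(M;b_0)$ and therefore satisfies $\psi(x';b)$. Moreover
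$$I(x';b)\le I(\bar a'\bar e;b)=I(\bar a';b).$$
Iterating gives copies of $x$ in $\psi(M;b)$ with arbitrarily small information about $b$. Compactness and (D3) finish the proof. ∎

## 6. Distal theories

We use the characterization of Chernikov and Simon [7]. A theory is distal exactly when each formula $\chi(x;a)$ has a formula $\xi(a;z)$ with the following property. For every finite $P\subseteq M^{|x|}$ with $|P|\ge2$ and every $a$, there is a tuple $b$ of coordinates of points of $P$ such that $\xi(a;b)$ holds and
$$\xi(a';b)\ \Longrightarrow\ \chi(M;a')\cap P=\chi(M;a)\cap P.$$
Closing a countable sublanguage under $\chi\mapsto\xi$ justifies the reduction to countable $L$.

*Proof of Theorem B for distal $T$.* Take $\xi$ for $\chi_1$, and put
$$W_b=\bigcup\{\chi_1(M;a'):\xi(a';b)\}.$$
Choose $0<\sigma<\epsilon$ with $|z|\sigma<\eta$. Choose $D\in\operatorname{dcl}(\emptyset)$ with $x\in D\subseteq M^m$ and $\delta(D)<\delta(x)+\sigma$.

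By the $\varepsilon$-net theorem [12], there is $P\subseteq D$ in $\operatorname{dcl}(\emptyset)$, with $|P|\ge2$ and $\delta(P)\le\sigma$, that meets every set $W_b\setminus\chi_1(M;a)$ having more than $|D|n^{-\sigma}$ points in $D$.

Choose $b\in\operatorname{dcl}(a_1)$ for $P$ and $a_1$ as above. Then $X_1\subseteq W_b$, and $W_b\setminus X_1$ misses $P$.

By thinness, every $u\in X_1\cap D$ satisfies $\delta(u/a_1)\le\delta(D)-\epsilon$. So $\delta(X_1\cap D)\le\delta(D)-\epsilon$ by (D2). Consequently
$$\delta(W_b\cap D)\le\delta(D)-\sigma<\delta(x).$$
Thus no copy of $x$ in $W_b$ is independent from $b$. But $x\in W_b$, $\bar ab\perp\bar e$ and $I(\bar a;b)\le\delta(b)\le|z|\sigma<\eta$. This contradicts Lemma 5.2(b). ∎

## 7. A lemma on matroids

In this section, types and indiscernibility refer to $L$, and independence refers to the matroid.

**Lemma 7.1.** *Let $P$ be the set of realizations of a complete type over a small set $A$, in a sort of finite dp-rank. Suppose $P$ carries a finitary matroid of infinite rank such that, for each $k\ge1$, the independent $k$-tuples are exactly the realizations of one complete type over $A$. Then every infinite $A$-indiscernible sequence in $P$ is independent or has rank one.*

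*Proof.* Otherwise such a sequence has finite rank $k\ge2$. Any $k$ of its terms are independent, and any $k+1$ form a circuit. Let $q$ exceed the dp-rank of the sort.

We first choose copies $L_1,\dots,L_q$ of the sequence, indexed by $\mathbb Z$, and $(k-2)$-tuples $c_2,\dots,c_q$ in general position. This means that $\bar c$, together with any $k$ terms from each $L_i$, is independent. To do so, start with a long independent tuple and extend $q$ of its $k$-blocks to copies of the sequence. General position is type-definable, so we may also assume that the $L_i$ are mutually indiscernible over $A\bar c$.

Let $t_i,t_i'$ be the terms of $L_i$ with indices $0,1$. Put $v_1=t_1$. For $i=2,\dots,q$, choose $v_i$ so that
$$(v_{i-1},t_i,c_i,v_i)$$
is a circuit. This is possible because $v_{i-1}$ lies in the span of $t_{<i},c_{<i}$, so $(v_{i-1},t_i,c_i)$ is an independent $k$-tuple.

Put $v=v_q$. Following the circuits backwards shows that $v_i\in\operatorname{span}(v,\bar c,t_{>i})$. Hence, for every $i$,
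$$t_i\in\operatorname{span}(v,\bar c,t_{\ne i}).$$

Let $L_i^-$ be the part of $L_i$ with negative indices. By (F1), the nonnegative part of some $L_i$ is indiscernible over $A\bar cvL_1^-\cdots L_q^-$. Put $S=\bar c\cup\bigcup_{j\ne i}L_j^-$. Since $t_i\in\operatorname{span}(S,v)$, also $t_i'\in\operatorname{span}(S,v)$. But $t_i,t_i'$ together raise the rank of $S$ by two, while $v$ raises it by at most one. ∎

## 8. Dp-minimal theories

*Proof of Theorem A.* By Proposition 4.2 it suffices to treat $m=\ell=1$. The extremal system then has $r=2$ and $s=0$. Fix $\sigma$ with $0<2\sigma<\eta$.

**Step 1: a unique generic type.** After naming countably many parameters of dimension zero, we can arrange:

> $(\dagger)$ If $x',x''$ are copies of $x$, $b$ is a tuple from $M$, and $I(x';b),I(x'';b)<\sigma/2$, then $x'$ and $x''$ have the same $L$-type over $b$.

Fix a formula $\psi$, and choose $D\in\operatorname{dcl}(\emptyset)$ with $x\in D\subseteq M$ and $\delta(D)<\delta(x)+\sigma/2$. Consider partitions of $D$ into pieces of size at least $|D|n^{-\sigma}$ such that, for any two pieces, some instance of $\psi$ contains one and misses the other. Choose such a partition in $\operatorname{dcl}(\emptyset)$ with as many pieces as possible. Let $Z$ be the piece containing $x$.

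There is a set $Q\in\operatorname{dcl}(\emptyset)$ of at most $n^{2\sigma}$ parameters that distinguish the pieces. For $y=a_{\ne i}$, Lemma 5.1 applies to every $b\in Q$, since $\delta(b)<\eta$. By (D2), the set of the corresponding parameters $b_0$ has dimension zero. These parameters distinguish points of $Y_i$ in different pieces. By (F2), $Y_i$ therefore meets only $n^{o(1)}$ pieces.

Thus $\delta(Z/a_{\ne i})=0$ for both $i$. Since $Z\in\operatorname{dcl}(\bar a)$, inequality (1) gives $\delta(Z/\emptyset)=I(\bar a;Z)=0$.

Name $Z$, so that every copy of $x$ lies in it. By maximality, for every $b$, one of $Z\cap\psi(M;b)$ and $Z\setminus\psi(M;b)$ has fewer than $|D|n^{-\sigma}$ elements. A copy $x'$ in that part satisfies $I(x';b)>\sigma/2$. Doing this for every $\psi$ proves $(\dagger)$.

**Step 2: a matroid.** Let $J$ be a countably infinite $\perp$-independent sequence of copies of $x$ with $\bar a\perp J$. Its terms are distinct, because $\delta(x)>0$ by (S3).

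Any two $\perp$-independent $k$-tuples of copies of $x$ have the same $L$-type. To see this, compare each with a third tuple independent from both, replacing one coordinate at a time by $(\dagger)$. So $J$ is an $L$-indiscernible set.

Call a finite $F\subseteq M\setminus J$ *free* if $J\cup F$ is an $L$-indiscernible set. The free $k$-tuples are the realizations of a single $L$-type over $J$, and they exist for every $k$. We check that the free sets form a matroid.

Let $F,G$ be free with $|G|=|F|+1$. Extend $J\cup G$ to an $L$-indiscernible set $J\cup\bigcup_{g\in G}J_g$, where the $J_g$ are disjoint infinite sequences outside $J$ and $g\in J_g$. By (F1), some $J_g$ is $L$-indiscernible over $JF$. In particular $g\notin F$.

By (F2), applied to $J\cup J_g$, each formula over $JF$ has the same truth value at $g$ as at all but finitely many elements of $J$. Hence $F\cup\{g\}$ is free. This is the augmentation axiom, so Lemma 7.1 applies with $A=J$.

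**Step 3: the contradiction.** Name $J$. By $(\dagger)$ over the previous base, every copy of $x$ is a free singleton. Also, if two copies satisfy $I(x';x'')<\sigma/2$, then $x'$ has the same $L$-type over $J_0x''$ as the elements of $J\setminus J_0$, for every finite $J_0\subseteq J$. So such copies form a free pair.

Consider a sequence $x=x_0,x_1,\dots$ indiscernible over $a_{\ne i}$. It lies in $Y_i$, whereas $J$ misses $Y_i$ by (S3). By (F2), it is not independent in the matroid. By Lemma 7.1, it has rank one. Thus adjacent copies of $x$ are parallel in the matroid.

Apply Lemma 5.2(a) with $b=x$ and $\tau=\sigma/2$. It gives a copy $x'$ parallel to $x$ with $I(x';x)<\sigma/2$. But such a pair is free, a contradiction. ∎

## 9. Stable theories

We use standard forking calculus [18]. A tuple $u$ *dominates* $v$ over a model if every tuple that forks with $v$ also forks with $u$. In a stable theory of finite dp-rank, all types of finite tuples have finite weight [17]. We need the following theorem.

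**Fact** (Hyttinen [14]; see also [18]). *In a stable theory in which all types of finite tuples have finite weight, every stationary type $p$ is domination equivalent to a finite product of weight-one types. That is, over a suitable model $M_1$, each realization of $p|M_1$ dominates, and is dominated by, a forking-independent tuple $(u^1,\dots,u^w)$ of weight-one elements, possibly imaginary.*

*Proof of Theorem B for stable $T$.*

**Step 1: choosing the base.** Definably closed subsets of $\mathbb U$ are elementary submodels. Start with $C=\operatorname{dcl}(\emptyset)$. Whenever a finite tuple $z$ from $M$ satisfies $\bar a\bar e\perp_Cz$ but forks with $x$ over $C\cap M$, replace $C$ by $\operatorname{dcl}(Cz)$. Take unions at limit stages. By local character, this stops at a countable stage.

Name the resulting set. Put $M_0=C\cap M$ and $p=\operatorname{tp}_L(x/M_0)$. Forking is over $M_0$ unless otherwise stated. We now have:

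> $(\ddagger)$ If $x'$ is a copy of $x$ and $x'\perp z$, then $x'$ does not fork with $z$.

Indeed, we may assume $x'=x$ and move $z$ over $x$ so that $\bar a\bar e\perp_xz$. Then $\bar a\bar e\perp z$.

Below, formulas may have parameters from $M_0$. These have dimension zero, so they do not affect Lemmas 5.1 and 5.2.

**Step 2: for $y=a_{\ne i}$, the tuple $y\bar e$ dominates $x$.** Suppose $b$ forks with $x$ but not with $y\bar e$. Take a Morley sequence $x,x_1,x_2,\dots$ in $\operatorname{stp}_L(x/M_0b)$ whose tail is forking-independent from $xy\bar e$ over $M_0b$.

Every term forks with $b$. By finite weight, the sequence is not forking-independent over $M_0$. Let $k$ be least such that $x,x_1,\dots,x_k$ is dependent. Then $\beta=(x_1,\dots,x_k)$ is a Morley tuple in $p$ that forks with $x$ but not with $y\bar e$. Choose a formula $\psi(u;\beta)$, true of $x$, whose instances along any infinite Morley sequence in $\operatorname{tp}_L(\beta/M_0)$ are inconsistent.

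Let $\beta'$ consist of $k$ copies of $x$ that are $\perp$-independent, with $\beta'\perp y\bar e$. By $(\ddagger)$ and stationarity, $\beta'$ has the same $L$-type as $\beta$ over $M_0y\bar e$. Hence $\psi(M;\beta')$ meets $Y_i$.

Lemma 5.1 gives a parameter $b_0$ for this intersection with $\delta(b_0/y\bar e)=0$. Take infinitely many $\perp$-independent copies of $\beta'$ over $y\bar eb_0$. All their entries are $\perp$-independent over the base, so the copies form a Morley sequence by $(\ddagger)$. Yet their instances of $\psi$ all have the same nonempty intersection with $Y_i$, a contradiction.

**Step 3: if $x_0,x_1$ are adjacent and $x_0$ forks with $b$, then so does $x_1$.** We may assume that $x=x_0,x_1,\dots$ is indiscernible over $y\bar e$, where $y=a_{\ne i}$. Choose $M_1\supseteq M_0$ as in the Fact, forking-independent from this sequence together with $y\bar eb$. Passing to $M_1$ preserves $L$-indiscernibility, the forking relations among these tuples, and the domination in Step 2. Work over $M_1$ for the rest of this step.

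For each $j$, take $\bar u_j=(u_j^1,\dots,u_j^w)$ for $x_j$ as in the Fact. By Ramsey's theorem and compactness, we may assume that $(x_j\bar u_j)_j$ is $L$-indiscernible.

Each $u_j^h$ forks with $x_j$, and hence with $y\bar e$. By finite weight, the sequence $(u_j^h)_j$ is not forking-independent.

Forking independence is a matroid on the realizations of a weight-one type. Indeed, an independent $k$-tuple has weight $k$, so it cannot fork with every entry of an independent $(k+1)$-tuple. By stationarity, Lemma 7.1 applies. Thus $u_1^h$ forks with $u_0^h$ for every $h$.

If $x_1$ did not fork with $b$, then $u_1^1,\dots,u_1^w,b$ would be forking-independent. Each of these forks with $\bar u_0$, which has weight $w$. This is impossible.

**Step 4: the contradiction.** By (S3), $X_1$ has no point in $M_0^m$. So $x$ forks with $a_1$. Apply Lemma 5.2(a) with $b=a_1$ and $\tau=\eta$, obtaining $(\bar a',x')$. By Step 3, $x'$ forks with $a_1$.

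Choose a formula $\psi(u;a_1)$ that is true of $x'$ and is not in the nonforking extension of $p$. Lemma 5.2(b), applied to the copy $(\bar a',x')$, gives a copy $x''$ of $x$ with $\psi(x'';a_1)$ and $x''\perp a_1$. This contradicts $(\ddagger)$. ∎
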